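# Integral Hecke algebras and the coherent cohomology of symplectic and unitary Shimura varieties at arbitrary primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Fakhruddin and Pilloni on integral Hecke operators for all Shimura varieties of symplectic type, and for unitary Shimura varieties at split places. All weights are allowed, including the singular ones. We also remove the hypothesis that $p$ is unramified, using splitting models.

## 1. Introduction

Fakhruddin and Pilloni attach to a weight $\kappa$ an order $\mathcal H^{int}_{p,\kappa}$ in the spherical Hecke algebra at an unramified prime $p$. They conjecture that it acts on the integral coherent cohomology of weight $\kappa$ [FP, Conjecture 4.16].

An example shows the difficulty. Consider Siegel modular forms of genus $2m+1$ and weight $m+1$, and let $T_1$ be the operator attached to $\mathrm{diag}(p,1,\dots,1,p^{-1})$. The conjecture predicts that $p^{-m-1}(T_1+1)$ is integral. This requires a cancellation between different double cosets, which appears on $q$-expansions as the divisibility of a quadratic Gauss sum. Over a totally real field in which $p$ is inert or ramified, the reduction of the correspondence also has components outside the ordinary locus. These matter for higher cohomology and are invisible on $q$-expansions.

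Let $F$ be a totally real field and $p$ any prime. We write $\bar X$ for a smooth toroidal compactification of the Pappas–Rapoport splitting model, and $D$ for its boundary. When $p$ is unramified, this is the usual integral model. The definition of $\mathcal H^{int}_{p,\kappa}$ extends directly to ramified primes (§2.3).

**Theorem 1.1** (§6). *Let $G=\mathrm{Res}_{F/\mathbb Q}\mathrm{GSp}_{2g}$. For every $F$, $g$, $p$ and $\kappa$, the algebra $\mathcal H^{int}_{p,\kappa}$ acts on $\mathrm R\Gamma(\bar X,\mathcal V_\kappa)$ and $\mathrm R\Gamma(\bar X,\mathcal V_\kappa(-D))$, extending the usual action on rational cohomology. More precisely, both complexes lift to the derived category of $\mathcal H^{int}_{p,\kappa}$-modules.*

**Theorem 1.2** (§5). *The same holds for a unitary similitude group of any signature attached to a CM extension $L/F$, provided the places of $F$ above $p$ split in $L$. There is no condition on the ramification of $p$ in $F$.*

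For $p$ unramified, [FP, Theorem 5.9] constructs the minuscule symplectic operators, and these generate the algebra only if $g=1$. In the unitary case, [FP, Theorem 7.5] constructs the generators but leaves their commutativity open. For $g=1$, operators at ramified primes are due to Emerton–Reduzzi–Xiao [ERX] and Diamond [Di]. A result for Siegel varieties ($F=\mathbb Q$) is announced in [Ra]. Boxer and Pilloni [BP] bound Hecke eigenvalues on rational interior cohomology for general groups, but such bounds do not give an action on the integral complexes.

**Remark 1.3.** We do not prove the conjecture for all Shimura varieties of abelian type. Unitary groups at inert places and orthogonal groups are not treated. Our argument needs an ordinary factor in a certain $p$-divisible group (Lemma 6.4), which need not exist for those groups.

The main step concerns the non-minuscule operators. If such an operator has a pole along the special fibre, we consider the principal symbol of its polar part. By degenerating an ordinary factor to a supersingular one, we show that a constant term detects this symbol. We then prove that the constant term is integral by factoring it into minuscule correspondences on a Kuga variety of smaller genus.

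Checking integrality in codimension one is the method of [FP]. Composing correspondences in cohomology with supports follows Chatzistamatiou–Rülling [CR]. The dimension bound of §3 is known at unramified primes, see [FC, Chapter VII] and [XZ].

### 1.1. Organisation of the paper

Section 2 introduces the models and generators of the Hecke algebra. Section 3 bounds the dimension of isogeny loci. Section 4 reduces the theorems to the integrality of the generators on the open Shimura variety. Section 5 treats the minuscule generators and Section 6 the others.

## 2. Shimura varieties and Hecke algebras

### 2.1. Group theoretic data

We call the situations of Theorems 1.1 and 1.2 cases (C) and (A). Put $H=\mathrm{GSp}_{2g}$ or $\mathrm{GL}_n$ accordingly. Then $G_{\mathbb Q_p}=\prod_{v\mid p}\mathrm{Res}_{F_v/\mathbb Q_p}H$, with an extra central factor $\mathbb G_m$ in case (A). The level at $p$ is the group of integral points, and the tame level is sufficiently small.

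Let $E/\mathbb Q_p$ be a large finite extension, with integers $\mathcal O$ and uniformizer $\varpi$. For a given $v$, let $\mathfrak o$ be the ring of integers of $F_v$, $\pi$ a uniformizer, and $q=\#\mathfrak o/\pi$. For half-integers $n=(n_\tau)$ indexed by the embeddings $\tau:F_v\to E$, put $\underline\pi^{\,n}=\prod_\tau\tau(\pi)^{n_\tau}$. Only its valuation matters.

### 2.2. Splitting models

Let $A$ be an abelian scheme over an $\mathcal O$-scheme, with the relevant endomorphisms and a prime to $p$ polarization. Its de Rham homology decomposes according to the places $v$ and the embeddings of their residue fields. In case (A) we keep one place of $L$ above each $v$.

Let $\mathcal M$ be one summand, and $\tau_1,\dots,\tau_e$ the corresponding embeddings of $F_v$. A splitting structure is a flag of $\mathfrak o$-stable subbundles
$$0=\mathcal F^0\subset\dots\subset\mathcal F^e\subset\mathcal M$$
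ending with the Hodge filtration. For $\tau=\tau_l$, we require that $\mathfrak o$ act through $\tau$ on $\mathcal S_\tau=\mathcal F^l/\mathcal F^{l-1}$, whose rank is given by the signature. Put
$$\mathcal P_\tau=\ker\big(\pi-\tau(\pi)\mid\mathcal M/\mathcal F^{l-1}\big),\qquad\mathcal Q_\tau=\mathcal P_\tau/\mathcal S_\tau .$$
The sheaf $\mathcal P_\tau$ is locally free of rank $2g$ or $n$. In case (C) it is symplectic and $\mathcal S_\tau$ is required to be Lagrangian.

Let $X$ be the resulting moduli scheme. The pairs $(\mathcal Q_\tau,\mathcal S_\tau)$ define a torsor under the Levi subgroup $M_\mu$. Any integral form of the representation of highest weight $\kappa=(\kappa_\tau)$ gives a bundle $\mathcal V=\mathcal V_\kappa$. We use the following results.

**(S1)** ([PR], [SZ]). The scheme $X$ is smooth, of relative dimension $d$. Its tangent vectors are the first order deformations of the flags $\mathcal F^\bullet$. Order all the embeddings $\tau$, compatibly with the orders above. The vector fields along which the Gauss–Manin connection preserves all steps before $\tau$ form a filtration of $\mathcal T_X$. Its graded pieces are $\mathcal T_\tau=\mathrm{Hom}(\mathcal S_\tau,\mathcal Q_\tau)$, where in case (C) we take symmetric homomorphisms. Put $d_\tau=\mathrm{rk}\,\mathcal T_\tau$.

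**(S2)** ([PR], [Gö1], [Gö2]). A non-central minuscule Hecke correspondence has a splitting model $\Gamma$, with proper maps $p_1,p_2:\Gamma\to X$. After a central twist it carries isogenies $\varphi$ and $\pi\varphi^{-1}$. It is smoothly equivalent to the product over $\tau$ of the standard local models over $\tau(\mathfrak o)$, compatibly with these maps on $(\mathcal P_\tau,\mathcal S_\tau)$. The local models are flat with reduced special fibre.

**(S3)** ([La, §§3.4, 4.3, 4.4]). For a smooth projective cone decomposition, there is a smooth toroidal compactification $\bar X$ and a map $\beta:\bar X\to X^{min}$. The strata of $X^{min}$ are, up to finite quotients, splitting models parametrizing the abelian parts of degenerations. Over a boundary stratum of relative dimension $d'$, the fibres of $\beta$ have dimension at most $d-d'-1$. If $\mathcal F$ is formally canonical, then
$$\mathrm R^i\beta_*\mathcal F(-D)=0\quad\text{for }i>0 .$$
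This applies to $\mathcal V$ and $\mathcal V^\vee\otimes\omega_{\bar X}(D)$. Indeed, on a boundary chart these bundles descend to the abelian scheme torsor, and are filtered with graded pieces coming from the stratum.

In case (C), the Shimura variety for $G$ is the quotient of a union of these PEL schemes by a free action of units. We define $X$, $\bar X$ and $\mathcal V$ by descent, as in [FP, §§5.3–5.5]. Each component then has a finite étale Galois cover of PEL type.

### 2.3. The integral Hecke algebra

The positive non-compact roots are the weights of $\mathcal T_\tau$. Let $\rho$ be the half sum of the positive roots and $\chi_\tau$ the dominant conjugate of $\kappa_\tau+\rho$.

For a dominant coweight $\lambda$ of $H$, let $T_\lambda$ be the double coset of $\lambda(\pi)^{-1}$. Its correspondence carries a quasi-isogeny $\varphi:A_1\to A_2$, and $T_\lambda$ acts by $\varphi_*^{-1}:p_2^*\mathcal V\to p_1^*\mathcal V$ followed by the trace of $p_1$.

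Write the Satake transform of $f$ as $\sum s_\nu(f)z^\nu$, where $z^\nu$ is the class of $\nu(\pi)^{-1}$. For dominant $\nu$ we have [FP, §3.2]
$$s_\lambda(T_\lambda)=q^{\langle\lambda,\rho\rangle},\qquad s_\nu(T_\lambda)\in q^{\langle\nu,\rho\rangle}\mathbb Z,\qquad s_\nu(T_\lambda)=0\ \text{ unless }\nu\le\lambda .\tag{2.1}$$

**Definition 2.1.** Let $\mathcal H^{int}_{v,\kappa}$ be the algebra of spherical functions $f$ with $s_\nu(f)\in\underline\pi^{\langle\nu,\chi\rangle}\mathcal O$ for all dominant $\nu$. Let $\mathcal H^{int}_{p,\kappa}$ be the tensor product of these algebras over the factors of $G_{\mathbb Q_p}$.

For unramified $p$, this is the $\mathcal O$-span of the algebra of [FP, Definition 4.8]. By triangularity, it is generated by any of its elements of the form
$$\underline\pi^{\langle\lambda,\chi-\rho\rangle}(T_\lambda+\text{lower terms}),$$
where $\lambda$ runs through generators of the monoid of dominant coweights. For $\lambda$ minuscule or central, no lower terms are needed. This gives generators in case (A).

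In case (C) we also need the coweights $\omega_k=(1^k,0^{g-k})$ of $\mathrm{Sp}_{2g}$, for $1\le k<g$. For self-dual lattices with $\pi\Lambda_2\subset\Lambda_1$, put
$$\delta(\Lambda_1,\Lambda_2)=\dim_{\mathbb F_q}(\Lambda_1+\Lambda_2)/\Lambda_1 .$$
Then $T_j=T_{\omega_j}$ is the sum over the lattices with $\delta=j$. Define $f_k=\sum_jc_jT_j$ by $c_j=0$ for $j>k$, $c_k=1$, and
$$\gamma_j:=\sum_{B\in\mathrm{Sym}_{g-j}(\mathbb F_q)}c_{j+\mathrm{rk}B}=0\qquad(0\le j<k).\tag{2.2}$$
Here $\mathrm{Sym}$ denotes symmetric matrices. The system determines the integers $c_j$ recursively, and $\gamma_k=1$. For example, $f_1=T_1+1-q^g$.

**Lemma 2.2.** *The element $\underline\pi^{\langle\omega_k,\chi-\rho\rangle}f_k$ belongs to $\mathcal H^{int}_{v,\kappa}$.*

*Proof.* We compute the constant term along the Siegel parabolic. Fix $\nu=\nu_{a,b}=(1^a,0^{g-a-b},(-1)^b)$. The lattices above the corresponding diagonal lattice are its translates by symmetric matrices $B$, with $B_{uw}$ taken modulo $\pi^{\nu_u+\nu_w}$. The condition $\pi\Lambda_2\subset\Lambda_1$ says that $B_{uw}\in\pi^{\max(\nu_u,\nu_w)-1}\mathfrak o$.

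Unless $\nu_u=\nu_w=0$, such an entry lies in $\mathfrak o$ or in $\pi^{\nu_u+\nu_w}\mathfrak o$, so it does not affect $\delta$. Hence $\delta$ is $a+b$ plus the rank modulo $\pi$ of the remaining block of $\pi B$. The constant term at $\nu_{a,b}$ is therefore a multiple of $\gamma_{a+b}$, and vanishes unless $a+b=k$.

Let $\rho_c$ be the half sum of the positive compact roots. Apply (2.1) to $\mathrm{GL}_g$, using $s_{\nu_{a,b}}(f_k)=q^{\langle\omega_k,\rho\rangle}$ for $a+b=k$. If $\nu$ is dominant for $\mathrm{GL}_g$ and $s_\nu(f_k)\neq0$, then $\nu\le\nu_{a,b}$ for a unique such pair, and
$$\mathrm{ord}_q\,s_\nu(f_k)\ge\langle\omega_k,\rho\rangle-\langle\nu_{a,b}-\nu,\rho_c\rangle\ge\langle\omega_k,\rho\rangle-\langle\nu_{a,b}-\nu,\kappa_\tau+\rho\rangle .$$
For each $\tau$, choose $\nu$ in its Weyl orbit so as to maximize $\langle\nu,\kappa_\tau+\rho\rangle$. The right side is then at least $\langle\omega_k,\rho-\chi_\tau\rangle+\langle\nu^{dom},\chi_\tau\rangle$. Averaging over $\tau$ proves the lemma. ∎

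## 3. The dimension of isogeny loci

Put $\mathbb F=\overline{\mathbb F}_p$. Quasi-isogenies are always compatible with the endomorphisms, and with the polarizations up to $F^\times$.

**Proposition 3.1.** *Let $X_1,X_2$ be splitting models of the same local type and dimension $d$. Let $Z$ be an integral scheme, of finite type and unramified over $(X_1\times X_2)_{\mathbb F}$. If there is a quasi-isogeny $\varphi:A_1\to A_2$ at its geometric generic point, then $\dim Z\le d$.*

*Proof.* The map $\varphi$ is defined over a finite separable extension $\mathbb F'$ of $\mathbb F(Z)$. Evaluate the Dieudonné crystals on a Cohen ring of $\mathbb F'$ with Frobenius lift $\sigma$, and identify the isocrystals by $\varphi$. In each summand we get two lattices $M_1,M_2$, stable under the connection $\nabla$, over a discrete valuation ring with uniformizer $\pi$. For $h=1,2$, the splitting structures give chains
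$$pM_h=N_h^0\subset\dots\subset N_h^e\subset M_h,\qquad\pi N_h^l\subset N_h^{l-1}.$$
Frobenius identifies $\sigma^*N_h^e$ with the lattice $N_h^0$ of the next summand.

Fix $\tau=\tau_l$. The pairs $(N_h^{l-1},N_h^l)$ define two facets of the building, so they lie in a common apartment. Choose a basis adapted to all four lattices, symplectic in case (C). For a root $\alpha$, let $\pi^{a_h}$ and $\pi^{b_h}$ generate the $\alpha$-components of the stabilizers of $N_h^{l-1}$ and $N_h^l$ in $\mathfrak{gl}_n$ or $\mathfrak{sp}_{2g}$. Then $|a_h-b_h|\le1$.

Let $\mathfrak a$ be the common stabilizer of the two $N_h^{l-1}$, and $\mathfrak a'$ that of all four lattices. The pair $\pm\alpha$ contributes to the length of $\mathfrak a/\mathfrak a'$ the amount
$$\begin{aligned}&\max(a_1,a_2,b_1,b_2)-\min(a_1,a_2,b_1,b_2)-|a_1-a_2|\\&\qquad\le\tfrac12\big(|a_1-b_1|+|a_2-b_2|\big)+\tfrac12\big(|b_1-b_2|-|a_1-a_2|\big).\end{aligned}\tag{3.1}$$
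The inequality holds because the closed path $a_1,a_2,b_2,b_1$ has length at least twice its diameter. It is strict if $a_1=b_2\ne a_2=b_1$. In that case we call $\alpha$ a *crossing*.

Summed over the pairs $\pm\alpha$, the first term on the right gives $d_\tau$. Summed also over $\tau$, the second term telescopes to zero, since Frobenius preserves relative positions. So the lengths of the modules $\mathfrak a/\mathfrak a'$ add up to at most $d$.

Let $\Theta_\tau\subset\mathrm{Der}_{\mathbb F}(\mathbb F')$ consist of the derivations preserving all steps before $\tau$ in both flags. Lift $\partial\in\Theta_\tau$ to the Cohen ring and write $\nabla_\partial=\partial+A_\partial$ in our basis. Then $A_\partial\in\mathfrak a$, and we get a linear map
$$\Theta_\tau\to\mathfrak a/\mathfrak a'\tag{3.2}$$
whose kernel is the next step of the filtration. The last step is zero by (S1). Hence $\dim Z\le d$. ∎

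**Corollary 3.2.** *If $\dim Z=d$, there is no crossing at the generic point, and every map (3.2) is surjective.* ∎

## 4. Correspondences and coherent cohomology

Let $\mathcal E$ be $\mathcal V$ or $\mathcal V(-D)$, and put $\mathcal E'=\mathcal E^\vee\otimes\omega_{\bar X}$. Take the closures in $X^{min}\times X^{min}$ of the Hecke correspondences at $p$, and form finite unions of set-theoretic composites. Let $Z$ run through their inverse images in $\bar X\times\bar X$.

At a geometric point of such a $Z$, the abelian parts of the two semi-abelian varieties are isogenous. In particular, one coordinate lies in $X$ if and only if the other does. Put $\partial Z=Z\setminus(X\times X)$.

**Lemma 4.1.** *Over $E$ and over $\mathcal O/\varpi$, we have $\mathrm H^i_Z(\mathcal E\boxtimes\mathcal E')=0$ for $i<d$, and $\mathrm H^i_{\partial Z}(\mathcal E\boxtimes\mathcal E')=0$ for $i\le d$.*

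*Proof.* By the Hochschild–Serre spectral sequence we may pass to the PEL cover. By symmetry we may assume that $\mathcal E$ is the subcanonical factor. By (S3), $\mathrm R\beta_*\mathcal E$ is an $\mathcal O$-flat sheaf. It therefore remains a sheaf $\mathcal F$ on each fibre.

By duality, the direct image of $\mathcal E\boxtimes\mathcal E'$ on $\bar X\times X^{min}$ is $\mathbb D(\mathcal E'\boxtimes\mathcal F)[-2d]$, where $\mathbb D$ is the Grothendieck dual. Computing with the residual complex, its cohomology with support in a closed set $Z'$ vanishes in degrees below $2d-\dim Z'$.

Consider a stratum of $X^{min}$ of dimension $d'$. The part of the image of $Z$ in $X^{min}\times X^{min}$ lying over it has dimension at most $d'$. This follows from finiteness in characteristic zero, and from Proposition 3.1 in characteristic $p$. By (S3), the images of $Z$ and $\partial Z$ in $\bar X\times X^{min}$ have dimensions at most $d$ and $d-1$. ∎

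A cohomological correspondence $p_2^*\mathcal E\to p_1^!\mathcal E$ pushes forward to a class in $\mathrm H^d_Z(\mathcal E\boxtimes\mathcal E')$, which we call its *kernel*. The toroidal correspondences of [FP, §4.5] give each Hecke operator a kernel over $E$. Call the operator *integral* if the restriction of this kernel to $X\times X$ comes from a class over $\mathcal O$.

**Proposition 4.2.** *The integral operators form an $\mathcal O$-algebra $\mathcal A$, and $\mathrm R\Gamma(\bar X,\mathcal E)$ lifts to the derived category of $\mathcal A$-modules, compatibly with the rational action.*

*Proof.* Put $\mathcal K=\varinjlim_Z\mathrm R\Gamma_Z(\mathcal E\boxtimes\mathcal E')[d]$. We first make $\mathcal K$ into an associative ring, in the $\infty$-categorical sense.

Let $f:\bar X\to\mathrm{Spec}\,\mathcal O$ be the structure map. Under the equivalence between kernels and functors [BFN], the monad $f^!f_*$ is an algebra for convolution, with kernel $\mathcal O_{\bar X}\boxtimes\omega_{\bar X}[d]$. The complexes supported on the union of the sets $Z$ form a monoidal subcategory. The right adjoint $\varinjlim\mathrm R\underline\Gamma_Z$ of its inclusion is therefore lax monoidal.

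We obtain a map of monads $\mathcal B\to f^!f_*$, where $\mathcal B=\varinjlim\mathrm R\underline\Gamma_Z(\mathcal O_{\bar X}\boxtimes\omega_{\bar X}[d])$. It gives a map of $\mathcal O$-algebras
$$\mathcal K=\mathrm{RHom}(\mathcal E,\mathcal B\mathcal E)\longrightarrow\mathrm{RHom}(\mathcal E,f^!f_*\mathcal E)=\mathrm{REnd}(\mathrm R\Gamma(\bar X,\mathcal E)).$$

By Lemma 4.1 and dévissage, $\mathcal K\otimes E$ and $\mathcal K\otimes^{L}E/\mathcal O$ lie in degrees $\ge0$. Moreover, restriction to $X\times X$ is injective on their $\mathrm H^0$. Hence $\mathcal K$ lies in degrees $\ge0$, and the sequence
$$0\to\mathrm H^0(\mathcal K)\to\mathrm H^0(\mathcal K\otimes E)\to\mathrm H^0(\mathcal K\otimes^{L}E/\mathcal O)$$
is exact. It follows that an operator is integral exactly when its kernel lies in $\mathrm H^0(\mathcal K)$.

The map from the Hecke algebra to $\mathrm H^0(\mathcal K\otimes E)$ is multiplicative, because this can be checked on $X_E\times X_E$, where the correspondences are finite étale. So $\mathcal A$ is an algebra. The ring maps $\mathcal A\to\mathrm H^0(\mathcal K)=\tau^{\le0}\mathcal K\to\mathcal K$ give the module structure. ∎

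Let $C$ be flat of pure relative dimension $d$, with proper maps $p_1,p_2$ to $X$. Then $p_1^!\mathcal O_X$ lies in degrees $\ge0$, and $\omega_{C/X}=\mathcal H^0(p_1^!\mathcal O_X)$ satisfies Serre's condition $S_2$. Cohomological correspondences on $C$ are thus sections of $\omega_{C/X}\otimes\mathrm{Hom}(p_2^*\mathcal V,p_1^*\mathcal V)$. Their integrality can be checked in codimension one, without any Cohen–Macaulay hypothesis.

## 5. Minuscule coweights

Let $\lambda$ be minuscule, and $\Gamma$ as in (S2). For central $\lambda$, take $\Gamma$ to be the graph of the corresponding automorphism of $X$.

**Lemma 5.1.** *At each generic point of its special fibre, $\Gamma$ is smooth, and there are $M_\mu$-dominant Weyl conjugates $\nu_\tau$ of $\lambda$ such that:*

1. *$\varphi$ acts on $(\mathcal Q_\tau,\mathcal S_\tau)$ by $\nu_\tau(\tau(\pi))$ in suitable bases;*
2. *$\det(dp_1)$ is divisible by $\underline\pi^{\langle\lambda-\nu,\rho\rangle}$.*

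*Proof.* Smoothness follows from (S2). The point corresponds to a generic point of the special fibre of each local model, whose local ring has uniformizer $\tau(\pi)$. Since $\varphi$ and $\pi\varphi^{-1}$ are integral, the elementary divisors are $1$ or $\tau(\pi)$. This gives (1).

View $\mathcal T_h=p_h^*\mathcal T_X$ as lattices in the generic tangent space of $\Gamma$. Then $\mathcal T_\Gamma\subset\mathcal T_1\cap\mathcal T_2$. As $\varphi$ is horizontal, the filtrations of (S1) agree generically, and their graded pieces are identified by $\mathrm{Ad}(\varphi)$.

The index of $\mathcal T_1\cap\mathcal T_2$ in $\mathcal T_1$ is at least the product of the corresponding indices on the graded pieces. At $\tau$, the exponent of $\tau(\pi)$ in that index is
$$\sum_{\alpha>0}\max(0,-\langle\alpha,\nu_\tau\rangle)=\langle\lambda-\nu_\tau,\rho\rangle,$$
the compact roots contributing zero. ∎

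**Proposition 5.2.** *For $\lambda$ minuscule or central, $\underline\pi^{\langle\lambda,\chi-\rho\rangle}T_\lambda$ is integral.*

*Proof.* On the smooth locus, $T_\lambda$ is the section $\det(dp_1)\otimes\varphi_*^{-1}$. By Lemma 5.1, the exponent of $\tau(\pi)$ in it is at least
$$\langle\lambda-\nu_\tau,\rho\rangle-\langle\nu_\tau,\kappa_\tau\rangle\ge\langle\lambda,\rho-\chi_\tau\rangle .\qquad∎$$

Theorem 1.2 follows from Propositions 4.2 and 5.2.

## 6. Non-minuscule coweights in the symplectic case

By Lemma 2.2 and Propositions 4.2 and 5.2, Theorem 1.1 is reduced to the following statement.

**Proposition 6.1.** *For $1\le k<g$, the operator $\underline\pi^{\langle\omega_k,\chi-\rho\rangle}f_k$ is integral.*

### 6.1. The polar part

Extend $\mathcal O$ so that its residue field is $\mathbb F$, and work on the PEL model. Consider the scheme of $v$-power quasi-isogenies $\varphi:A_1\to A_2$ which preserve polarizations and level structures, and for which $\pi\varphi$ is an isogeny at $v$. It is finite and unramified over $X\times X$. Let $C$ be the closure in it of the correspondences $T_0,\dots,T_k$. By flatness, $\pi\varphi^{\pm1}$ preserve the splitting structures on $C$.

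Our operator defines a section
$$\xi\in\mathrm H^0\big(C,\omega_{C/X}\otimes\mathrm{Hom}(p_2^*\mathcal V,p_1^*\mathcal V)\big)[1/p],$$
and we shall show that $\xi$ is integral. The similitude factor of $\varphi$ is $1$. We may therefore regard $\kappa_\tau$ as a weight of $\mathrm{GL}(\mathcal Q_\tau)=\mathrm{GL}_g$, with $\rho=(g,\dots,1)$.

We use two facts.

**Locality.** By Serre–Tate theory, the completion of $(C,\xi)$ at a geometric point depends only on the quasi-isogeny $\mathcal G_1\to\mathcal G_2$ of polarized $p$-divisible groups with splitting structure. The places other than $v$ contribute a smooth factor on which the correspondence is the identity.

**Realization.** Suppose $v$ is the only place above $p$. Then every principally polarized $p$-divisible $\mathfrak o$-module over $\mathbb F$ with splitting structure occurs on the model of the appropriate genus. Indeed, it lifts to characteristic zero, so its isocrystal is $\mu$-admissible. For Hodge type data which are quasi-split at $p$, all $\mu$-admissible classes occur [KMS, Theorem 1]. It remains to modify the abelian variety by an isogeny.

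By these two facts we may change $F$, and assume that $v$ is the only place above $p$.

Suppose that $\xi$ is not integral. Let $a\ge1$ be minimal with $\varpi^a\xi$ integral, and let $x\ne0$ be the reduction of $\varpi^a\xi$. Since $\omega_C/\varpi$ embeds in the dualizing sheaf of $C_{\mathbb F}$, the module generated by $x$ has no embedded points. Its reduced support has pure dimension $d$.

At a geometric point of $C_{\mathbb F}$ we have the lattices of §3, with $\pi N_1^l\subset N_2^l\subset\pi^{-1}N_1^l$. For $\tau=\tau_l$, let $j_\tau$ be the rank of $\pi\varphi$ on $\mathcal P_\tau$. It equals the length of $(N_1^{l-1}+N_2^{l-1})/N_1^{l-1}$.

**Lemma 6.2.** *If the point is the specialization of a pair of lattices $\Lambda_1,\Lambda_2$, then $j_\tau\le\delta(\Lambda_1,\Lambda_2)$ for all $\tau$.*

*Proof.* The lattice $\Lambda_1+\Lambda_2$ defines a $p$-divisible group $\mathcal G_3$ over the valuation ring. Its splitting structure, obtained by saturation, is compatible with the isogenies from $\mathcal G_1$ and $\mathcal G_2$. So $N_3^l\supset N_1^l+N_2^l$. The length of $N_3^l/N_1^l$ is independent of $l$, since all steps have length $g$. It is independent of the summand, by Frobenius. Hence it equals $\delta(\Lambda_1,\Lambda_2)$. ∎

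Choose a value $(j_\tau)$ taken on the support of $x$, with $\sum j_\tau$ maximal. Let $S$ be the locus in the reduced support where this value is taken. By semicontinuity, $S$ is open in the support. Put
$$j=\max_\tau j_\tau\le k,\qquad r=g-j>0 .$$

### 6.2. Local geometry of the support

**Lemma 6.3.** *The scheme $S$ is smooth at every geometric point without crossing.*

*Proof.* The kernel of $\pi\varphi^{-1}:\mathcal G_2[\pi]\to\mathcal G_1[\pi]$ has constant fibre rank over the reduced scheme $S$, so it is flat. Dividing $\mathcal G_1$ by the image gives isogenies $\mathcal G_1\to\mathcal G_3\leftarrow\mathcal G_2$ over $S$, with $M_3=M_1+M_2$ at geometric points. The map $\mathcal F_1^l\oplus\mathcal F_2^l\to\mathcal M_3$ also has constant rank, so its cokernel is locally free.

A tangent vector to $S$ is determined by its first order deformations $t_h^l:N_h^l\to M_h/N_h^l$ of the two flags. For $c\in\{0,1,-1\}$, these satisfy
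$$t_1^l=t_2^l\quad\text{on }N_1^l\cap\pi^cN_2^l,\quad\text{modulo }N_1^l+\pi^cN_2^l .\tag{6.1}$$
Here $t_2^l$ is transported to $\pi^cN_2^l$ by scaling. For $c=0$, the condition expresses the flatness just proved. For $c=\pm1$, it says that $\pi\varphi^{\mp1}$ preserves the flags.

Filter the solutions of (6.1) as in (S1). On the graded piece at $\tau$, the $\alpha$-component of $t_h^l$ vanishes unless $b_h=a_h+1$, and then it lies in $(\pi^{a_h})/(\pi^{b_h})$. Choose $c$ so that $N_1^l$ and $\pi^cN_2^l$ agree in the target coordinate of $\alpha$. Then (6.1) says that the two $\alpha$-components agree modulo $\pi^{\min(b_1,b_2)}$.

If both components are allowed, the solutions have dimension one. If only the first is allowed, it can be nonzero only if $b_2\le a_1$. In the absence of a crossing, this means $a_2\le a_1$. The other case is symmetric. So the dimension is always at most
$$\max(a_1,a_2,b_1,b_2)-\max(a_1,a_2).$$
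By (3.1), the solutions of (6.1) have dimension at most $d$. As $S$ has pure dimension $d$, it is smooth, and (6.1) describes its tangent space. ∎

Put $\mathcal G''=(\mu_{p^\infty}\times\mathbb Q_p/\mathbb Z_p)\otimes\mathfrak o^r$, with its standard principal polarization.

**Lemma 6.4.** *At a general closed point $z$ of a component of $S$, there is no crossing, and*
$$(\mathcal G_1,\mathcal G_2,\varphi)\simeq(\mathcal G_1',\mathcal G_2',\varphi')\times(\mathcal G'',\mathcal G'',\mathrm{id})$$
*compatibly with all structures.*

*Proof.* We work at the generic point, where Corollary 3.2 applies. Put
$$\bar N^l=(N_1^l\cap N_2^l)/\pi(N_1^l+N_2^l).$$
This symplectic space is spanned by the coordinates in which the two lattices agree. Let $U$ be the kernel of $\bar N^{l-1}\to\bar N^l$.

We claim that $U$ has codimension at least $r$. Let $\epsilon_c,\epsilon'_c\in\{0,\pm1\}$ be the exponents of $N_2$ relative to $N_1$ in the coordinate $c$, at the steps $l-1$ and $l$. If their supports were not nested, there would be coordinates $c,c'$ with $(\epsilon_c,\epsilon'_c)=(0,-1)$ and $(\epsilon_{c'},\epsilon'_{c'})=(1,0)$. The root $e_c+e_{c'}$ would then be a crossing. So the lattices agree at both steps in at least $r$ dual pairs of coordinates. One vector from each pair survives in $\bar N^l$, which proves the claim.

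Let $I\subset\bar N^{l-1}$ be a subspace stable under $\nabla_\partial$ for $\partial\in\Theta_\tau$. Suppose that $0\neq m\in I\cap U$. The space $U$ is a coordinate subspace stable under $\mathfrak a'$. Both (3.2) and $\mathfrak a\to\mathfrak{sp}(\bar N^{l-1})$ are surjective. Differentiating $m$ therefore gives
$$\bar N^{l-1}=\mathfrak{sp}(\bar N^{l-1})\,m\subset I+U .$$
So either $I\cap U=0$ or $I+U=\bar N^{l-1}$. In both cases, if $\dim I\ge r$, then the image of $I$ in $\bar N^l$ has dimension at least $r$.

Apply this successively to the images of $\bar N^0$ under the inclusions and Frobenius. These subspaces are images of lattices stable under $\nabla$. We find that every power of Frobenius has rank at least $r$ on each summand of $(M_1\cap M_2)/\pi(M_1+M_2)$. This property, and the absence of crossings, persist at a general closed point.

At such a point, $\varphi$ has at least $r$ unit elementary divisors on the slope zero part. The corresponding summand and its dual give the decomposition. The splitting structures decompose too, because $\pi^{e-l}\mathcal F^e\subset\mathcal F^l\subset\mathcal F^e[\pi^l]$ and these two bounds agree on the ordinary summand. ∎

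### 6.3. The principal symbol

Let $\mathcal I$ be the ideal of $S$, and $\mathcal N$ its normal bundle in $(X\times X)_{\mathbb F}$. Along a given component of the smooth locus, let $m$ be the largest integer with $\mathcal I^mx\ne0$. Multiplication defines a regular, nonzero section
$$\Sigma(x)\in(\mathrm{Sym}^m\mathcal N^\vee)^\vee\otimes\omega_{S/X}\otimes\mathrm{Hom}(p_2^*\mathcal V,p_1^*\mathcal V),$$
where $\omega_{S/X}=\omega_S\otimes p_1^*\omega_X^{-1}$. Fix $z$ as in Lemma 6.4, with $\Sigma(x)_z\ne0$.

Let $\mathbb G_m$ act on the de Rham homology of $\mathcal G''$ with weight $1$ on the multiplicative part and $-1$ on the étale part. Let it act trivially on that of $\mathcal G'_h$. This grades the fibres at $z$ of all our bundles. In particular, $\mathcal T_X=\mathcal T^0\oplus\mathcal T^1\oplus\mathcal T^2$, where $\mathcal T^2$ consists of the deformations of $\mathcal G''$.

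The equations (6.1) respect the grading. Applying (3.1) separately to the roots of absolute weight $0$, $1$ and $2$ gives $\dim\mathcal T_S^w\le\dim\mathcal T^w$. Equality holds because the total dimensions agree. Therefore:

- $\mathcal N_z$ has weights $0,1,2$;
- $\omega_{S/X}$ has weight $0$;
- $\mathcal T_S^2$ is the diagonal in $\mathcal T^2\oplus\mathcal T^2$, by (6.1).

Let $\hat X_h$ be the completion of $X$ at $p_h(z)$, and $\hat C$ that of $C$ at $z$. The multiplicative part of $\mathcal G''$ lifts uniquely to a subgroup $\mathcal G^+$ over $\hat X_h$. Let $\mathcal G_h^0$ be its orthogonal, so that $\mathcal G_h^0/\mathcal G^+$ deforms $\mathcal G_h'$. As in Lemma 6.4, splitting structures on $\mathcal G_h$ correspond to those on this quotient.

The subgroup $\mathcal G^+$ gives rank $r$ subbundles of the $\mathcal Q_\tau$, hence a filtration of $\mathcal V$. At $z$, its steps are the sums of the weight spaces of weight $\ge w$. Since $\varphi$ preserves $\mathcal G^+$ on $\hat C$, the sections $\xi$ and $x$ preserve this filtration. So $\Sigma(x)_z$ involves only weights $\ge0$ in each of its three tensor factors.

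**Lemma 6.5.** *The vector $\Sigma(x)_z$ has weight zero.*

*Proof.* Let $\mathsf E$ be the universal deformation over $\mathbb F[[t]]$ of a supersingular elliptic curve, and put $\mathcal L=\mathrm{Lie}\,\mathsf E$. Replace $\mathcal G''$ by $\mathsf E[p^\infty]\otimes\mathfrak o^r$ in Lemma 6.4. By realization and Serre–Tate theory, this defines an arc in the scheme of quasi-isogenies.

Over an algebraic closure of $\mathbb F((t))$, the local datum of the arc is isomorphic to that of $z$. By locality, its generic point lies in the support of $x$, and hence so does its closed point. At the closed point, the lattices have the same relative positions as at $z$. So this point lies in $S$, and $S$ is smooth there by Lemma 6.3. By locality again, $x$ has order $m$ along the component containing the arc. Its symbol is therefore regular along the arc.

Along the arc, the weight $w$ summand of each of our bundles is a constant space tensored with $\mathcal L^w$. For $\mathcal V$ this is clear. The summands of $\mathcal T_X$ and $\mathcal T_S$ are associated with representations of the Borel subgroup of $\mathrm{SL}_2$ stabilizing the Hodge line of $\mathsf E$. Each has a single weight, so the unipotent radical acts trivially.

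By locality, the weight $w$ part of the symbol along the arc is the weight $w$ part of $\Sigma(x)_z$ times $\ell^w$. Here $\ell$ is the basis of $\mathcal L$ given by an isomorphism $\hat{\mathsf E}\simeq\hat{\mathbb G}_m$ at the geometric generic point. Now $\ell^{1-p}$ is the Hasse invariant, so $\ell$ has a pole at $t=0$. Thus the parts with $w>0$ vanish. ∎

### 6.4. The constant term

By realization, we may regard $\mathcal G_1'$ and $\mathcal G_2'$ as points of the splitting model $X'$ of genus $j$, related by $\varphi'$. Let $Y=(A')^r\to X'$ be the Kuga variety. Up to prime to $p$ isogeny, it parametrizes extensions of $A'$ by a torus of $\mathfrak o$-rank $r$. Its completion $\hat Y_h$ at the origin is the deformation space of $\mathcal G_h^0$. We suppress prime to $p$ isogenies, which do not affect these completions.

The map $\hat X_h\to\hat Y_h$ is formally smooth. Its fibre is the Serre–Tate torus of $\mathcal G''$, with tangent space $\mathcal T^2$. The map
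$$\psi:\hat C\to\hat X_1\times\hat Y_2$$
is finite, since its closed fibre lies in the $\pi$-torsion of that torus.

The bundle $\mathrm{gr}\,\mathcal V$ comes from $X'$, and $\varphi$ acts on it through $\varphi'$. We can thus form the trace $\psi_*(\mathrm{gr}\,\xi)$, which we call the *constant term*.

**Lemma 6.6.** *We have $\psi_*(\mathrm{gr}\,x)\ne0$.*

*Proof.* Since $\mathcal T_S^2$ is diagonal, $\psi$ embeds the completion of $S$ as a smooth closed subscheme. Every conormal vector of weight zero is then the differential of a function on $(\hat X_1\times\hat Y_2)_{\mathbb F}$ vanishing on $S$.

By Lemma 6.5, $\Sigma(x)_z$ has weight zero in each tensor factor. So there are such functions $u_1,\dots,u_m$ for which $u_1\cdots u_m\,\mathrm{gr}\,x$ is a nonzero section of $\omega_{S/X}\otimes\mathrm{Hom}(p_2^*\mathrm{gr}\,\mathcal V,p_1^*\mathrm{gr}\,\mathcal V)$. The trace is injective on these sections and commutes with multiplication by the $u_i$. ∎

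**Lemma 6.7.** *The constant term $\psi_*(\mathrm{gr}\,\xi)$ is integral.*

*Proof.* **Step 1: the generic fibre.** Fix a point of $\hat X_1$ in characteristic zero. Split the filtration of its Tate module as $\Lambda_1=\Lambda^+\oplus\Lambda_1'\oplus\Lambda^-$. A point of $\hat C$ above it is a lattice $\Lambda_2$ with the same $\Lambda^+$ and some middle graded piece $\Lambda_2'$.

Lemma 6.2, applied to $\varphi'$, shows that $\delta(\Lambda_1',\Lambda_2')=j$, the largest possible value. Equivalently,
$$\Lambda_1'+\Lambda_2'=\pi^{-1}(\Lambda_1'\cap\Lambda_2').\tag{6.2}$$

Write $\Lambda_2=n(\Lambda^+\oplus\Lambda_2'\oplus\Lambda^-)$, with $n$ in the unipotent radical of the parabolic defined by $\Lambda^+$. This radical is an extension of $\Lambda_1'[1/p]^r$ by $\mathrm{Sym}_r(F_v)$. Let $\theta$ be the image of $n$ in the quotient. The Tate module $\Lambda_2^0$ of $\mathcal G_2^0$ records the class of $\theta$ modulo $(\Lambda_2')^r$. The condition $\pi\Lambda_2\subset\Lambda_1$ forces $\pi\theta\in(\Lambda_1'\cap\Lambda_2')^r$. By (6.2), the possible lattices $\Lambda_2^0$ are therefore indexed by
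$$\theta\in\big((\Lambda_1'+\Lambda_2')/\Lambda_2'\big)^r.\tag{6.3}$$

For such a $\theta$ we can write $n=n_1Bn_2$. Here $n_1$ fixes $\Lambda_1$, $n_2$ fixes $\Lambda^+\oplus\Lambda_2'\oplus\Lambda^-$, and $B\in\mathrm{Sym}_r(F_v)$. So the lattices $\Lambda_2$ above a given $\Lambda_2^0$ are indexed by $\pi B\in\mathrm{Sym}_r(\mathbb F_q)$, and
$$\delta(\Lambda_1,\Lambda_2)=j+\mathrm{rk}(\pi B).$$
They all have the same specialization, since over $\mathbb F$ there are no nonzero maps between étale and multiplicative $p$-groups.

Hence the constant term is $\gamma_j\,\underline\pi^{\langle\omega_k,\chi-\rho\rangle}J$. Here $J$ is the pullback of the kernel on $\hat Y_1\times\hat Y_2$ which sums $(\varphi'_*)^{-1}$ over the lattices (6.3) with the prescribed specialization. If $j<k$, the constant term is zero by (2.2). From now on $j=k$, so $r=g-k$ and $\gamma_k=1$.

**Step 2: factorization of $J$.** Let $\Gamma$ be the minuscule correspondence on $X'$, with isogeny $\phi$, and put $\phi^t=\pi\phi^{-1}$. On one factor of $Y$, we can lift $\Gamma$ in two ways, relating a source point $y$ to a target point $y'$:

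- **(a)** $y=\phi^ty'$. On Tate modules, this takes all overlattices with the same toric part and the prescribed abelian part.
- **(b)** $y'=\phi y$. Up to scaling by $\pi$, this takes the inverse image of the prescribed sublattice of the abelian part.

Let $\Gamma_1$ use (a) on $\lfloor r/2\rfloor$ factors and (b) on the others. Let $\Gamma_2$ make the opposite choices. Both are abelian schemes over $\Gamma$, and both are proper over $Y$.

Compose the two cohomological correspondences on the derived fibre product $\Gamma_1\times_Y\Gamma_2$. Over $\hat Y_1\times\hat Y_2$, retain the part where $\phi_2\phi_1$ specializes to $\pi\varphi'$. This part is open and closed, because the scheme of isogenies is finite over $X'\times X'$.

By (6.2), the intermediate lattice on the generic fibre is unique, equal to $\Lambda_1'+\Lambda_2'$. On one factor, (a) followed by (b) lets $\theta$ run through $\Lambda_1'/(\Lambda_1'\cap\Lambda_2')$. The opposite order lets it run through $(\Lambda_1'+\Lambda_2')/\Lambda_2'$. Thus each class in (6.3) occurs exactly once.

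The composite is therefore $J$, except that it acts on coefficients by $(\pi\varphi')_*^{-1}$ instead of $(\varphi'_*)^{-1}$. Its support satisfies $\pi y_2=(\pi\varphi')y_1$, so by Proposition 3.1 its fibres over $\mathcal O$ have the expected dimension. The local cohomology group containing it is then torsion free. So divisibility bounds for the two factors give a divisibility bound for $J$.

**Step 3: the estimate.** Decompose $\mathrm{gr}\,\mathcal V$ by the central characters of the groups $\mathrm{GL}_k$, and fix a summand. We compute the exponent of $\tau(\pi)$, omitting $\tau$ from the notation.

In a weight of the representation $\kappa$, the sum of any $t$ coordinates lies between $\kappa_{g-t+1}+\dots+\kappa_g$ and $\kappa_1+\dots+\kappa_t$. It follows that all $\mathrm{GL}_k$-weights of our summand are dominated by a single dominant weight $\kappa'$ satisfying
$$\kappa_i\ge\kappa_i'\ge\kappa_{i+r}\qquad(1\le i\le k).\tag{6.4}$$
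Namely, $\kappa'$ is the lexicographically largest sequence with these bounds and the given sum. Put $\eta_i=\kappa_i'+k+1-i$.

Consider a step using (a) on $u$ factors, and a generic point where $\phi$ has type $(1^t,0^{k-t})$ on $\mathcal Q_\tau$. By Lemma 5.1, the Jacobian on the base contributes at least $(k-t)(k-t+1)/2$. The Jacobian along the fibres contributes $u(k-t)$. The coefficients contribute at least $-\sum_{i\le t}\kappa'_i$. The total is at least
$$\frac{k(k+1)}2+ku-\sum_{i=1}^k\max(0,\eta_i+u).$$

Add these bounds for $u=\lfloor r/2\rfloor$ and $u=\lceil r/2\rceil$. Add also $\sum\kappa_i'$, to pass from $\pi\varphi'$ to $\varphi'$. The two integers $\eta_i+u$ differ by at most one, so they never have strictly opposite signs. The exponent in $J$ is therefore at least
$$\frac{k(k+1)}2+\frac{kr}2-\sum_{i=1}^k\Big|\eta_i+\frac r2\Big|=\langle\omega_k,\rho\rangle-\sum_{i=1}^k\max(\eta_i+r,-\eta_i).$$

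By (6.4), we have $\eta_i+r\le(\kappa+\rho)_i$ and $-\eta_i\le-(\kappa+\rho)_{i+r}$. Since $\eta_i$ decreases, the maximum is attained by its first argument for $i\le t_0$ and by its second for $i>t_0$, for some $t_0$. The indices $1,\dots,t_0$ and $t_0+r+1,\dots,g$ are distinct. So the last sum is at most the sum of the $k$ largest absolute values of the coordinates of $\kappa+\rho$, which is $\langle\omega_k,\chi\rangle$.

Thus $J$ is divisible by $\underline\pi^{\langle\omega_k,\rho-\chi\rangle}$, as required. ∎

### 6.5. Proof of Proposition 6.1

The section $\psi_*(\mathrm{gr}\,x)$ is the reduction of $\varpi^a\psi_*(\mathrm{gr}\,\xi)$, with $a\ge1$. It vanishes by Lemma 6.7, which contradicts Lemma 6.6. Hence $\xi$ is integral. This proves Proposition 6.1 and Theorem 1.1. ∎
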